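\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\WO}{\operatorname{WO}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bA}{\mathbf A}
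\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bO}{\mathbf O}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}

\begin{document}

\title[Whittaker quotients and the adapted parabolic]{Whittaker quotients of Schwartz functions on $G$-spaces are determined by the adapted parabolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the set of rational points of a smooth irreducible variety with an action of a reductive group $G$, over a local field of characteristic zero. Gourevitch and Sayag gave an upper and a lower bound, in terms of the moment map, for the set of nilpotent elements at which the Schwartz space of $X$ has a non-zero generalized Whittaker quotient. We compute this set, with no further assumption on $G$, $X$ or the field. It coincides with their upper bound, and it equals $G\cdot\fp^\bot$, where $P$ is the adapted parabolic of $X$. The answer is the same for all degenerate Whittaker quotients. For $X=G/H$ it does not change under twisting by a character of $H$.

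If $G/H$ is quasi-affine, for example if $H$ is unimodular, we show that a single irreducible distinguished representation already has all these quotients. This gives exact criteria for the existence of generic and of infinite-dimensional distinguished representations, without assuming that $H$ is spherical.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a local field $F$ of characteristic zero and a connected reductive $F$-group $\bG$. Groups and varieties over $F$ are denoted by bold letters, their $F$-points by ordinary letters, and Lie algebras by gothic letters. Let $\cN\subset\fg^*$ be the set of nilpotent elements. Each $\varphi\in\cN$ defines a generalized Whittaker quotient $\pi_\varphi$ of any smooth representation $\pi$ of $G$, and we put
$$\WO(\pi):=\{\varphi\in\cN\mid \pi_\varphi\neq0\}.$$
More generally, there is a degenerate Whittaker quotient $\pi_{S,\varphi}$ for each Whittaker pair $(S,\varphi)$, see \S\ref{subsec:Whit}.

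For an irreducible representation of a $p$-adic group, the closure of $\WO(\pi)$ is the wave-front set $\overline{\WF}(\pi)$ by M{\oe}glin and Waldspurger \cite{MW} and Varma \cite{Var}. Deng \cite{Deng} recently showed that it is not necessary to take the closure. We are interested in a representation that is usually far from admissible: the Schwartz space $\Sc(X)$, where $\bX$ is a smooth irreducible $\bG$-variety with $X\neq\emptyset$. Its Whittaker quotients control those of the representations distinguished by $X$.

Let $\mu:T^*X\to\fg^*$ be the moment map, and let $\cM$ be the closure of $\Im\mu$ in the topology given by $F$. Generalizing work of Prasad and Sakellaridis \cite{Pra} on regular $\varphi$, Gourevitch and Sayag \cite[Theorem A]{GS} proved that
\begin{equation}\label{=GS}
\Im\mu\cap\cN\subset\WO(\Sc(X))\subset\cM\cap\cN ,
\end{equation}
where for Archimedean $F$ the first inclusion assumes that $\bX$ is quasi-projective. The two bounds can be far apart: for $\mathrm{SL}_2(\R)/\mathrm{SO}_2(\R)$ they are $\{0\}$ and $\cN$.

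Our main result determines $\WO(\Sc(X))$. Let $\bP$ be an $F$-adapted parabolic of $\bX$ in the sense of Knop and Kr\"otz \cite{KK}. This is the stabilizer of the generic orbits of a minimal parabolic $F$-subgroup, see \S\ref{sec:Geo}.

\begin{introthm}[\S\ref{sec:PfMain}]\label{thm:main}
We have
$$\WO(\Sc(X))=\cM\cap\cN=G\cdot\fp^\bot .$$
Furthermore, for every Whittaker pair $(S,\varphi)$, the quotient $\Sc(X)_{S,\varphi}$ is non-zero if and only if $\varphi\in G\cdot\fp^\bot$.
\end{introthm}

These equalities appear in \cite[Remark 1.1]{GS} as a conditional statement: $X$ is assumed there to be homogeneous, spherical and unimodular, and the inclusion $\cM\cap\cN\subset G\cdot\fp^\bot$ is taken as a hypothesis. For real flag varieties, the non-vanishing of $\Sc(X)_\varphi$ is due to Gourevitch, Sahi and Sayag \cite{GSS}.

We now pass to the twisted setting. Let $\bH\subset\bG$ be any $F$-subgroup. Throughout the paper, a character $\chi$ of $H$ is taken to be of the form considered in \cite{GS}, namely
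\begin{equation}\label{=chi}
\chi=(\xi_a\circ\zeta)\cdot(\xi_m\circ\theta).
\end{equation}
Here $\zeta:\bH\to\mathbb G_a$ and $\theta:\bH\to\mathbb G_m$ are algebraic homomorphisms, $\xi_a$ is a fixed non-trivial unitary character of $F$, and $\xi_m$ is a character of $F^\times$. We also allow products of finitely many such characters. Let $\Sc(G)_{H,\chi}$ be the twisted coinvariants for the right action of $H$, and let $p_\fh:\fg^*\to\fh^*$ be the restriction. By \cite[Theorem B]{GS}, the set $\WO(\Sc(G)_{H,\chi})$ lies between the nilpotent parts of $G\cdot p_\fh^{-1}(d\zeta)$ and of $\overline{G\cdot Fp_\fh^{-1}(d\zeta)}$. Both bounds involve $\zeta$, but it turns out that the answer does not.

\begin{introthm}[\S\ref{sec:PfMain}]\label{thm:twisted}
Let $\bP$ be an adapted parabolic of $\bG/\bH$. For every $\chi$ we have
$$\WO(\Sc(G)_{H,\chi})=\overline{G\cdot Fp_\fh^{-1}(d\zeta)}\cap\cN=\overline{G\cdot\fh^\bot}\cap\cN=G\cdot\fp^\bot .$$
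Furthermore, $(\Sc(G)_{H,\chi})_{S,\varphi}\neq0$ if and only if $\varphi\in G\cdot\fp^\bot$.
\end{introthm}

The upper bounds in both theorems come from the following geometric statement, in which $\fg_x$ is the Lie algebra of the stabilizer of $x$.

\begin{introthm}[\S\ref{sec:PfGeo}]\label{thm:geo}
Every nilpotent element in the closure of $\bigcup_{x\in X}[\fg_x,\fg_x]^\bot$ lies in $G\cdot\fp^\bot$.
\end{introthm}

For quasi-split $\bG$, a theorem of Knop \cite{Kno1} implies that elements of $\cM\cap\cN$ can be conjugated into $\fp^\bot$ over $\overline F$, see \cite[Appendix A]{Pra} and \cite[\S4]{GS}. This is strictly weaker than conjugacy over $F$. For example, let $\mathrm{Sp}_4(F)$ act on $F^4$, with $F\neq\C$, and view $\fg^*$ as the space of quadratic forms on $F^4$. All the elements of $G\cdot\fp^\bot$ are products of two $F$-linear forms, while $\bG\cdot\fp^\bot$ also contains anisotropic binary forms.

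Our proof does not use Knop's theorem. We degenerate the stabilizers to a subalgebra normalized by the nilpotent element, and then apply a theorem of Borel and Tits, which produces a parabolic subgroup defined over $F$.

Let $\Irr(G)$ denote the irreducible smooth admissible representations of $G$, taken to be Casselman--Wallach representations if $F$ is Archimedean. Let $\Irr(G)_{H,\chi}$ consist of those that have a non-zero (continuous) $(H,\chi)$-equivariant functional. By \cite[Corollaries C and D]{GS}, for such $\pi$ the set $\WO(\pi)$ lies in $\overline{G\cdot Fp_\fh^{-1}(d\zeta)}$, and so does $\overline{\WF}(\pi)$ in the $p$-adic case. Theorem \ref{thm:twisted} therefore gives an explicit bound.

\begin{introcor}\label{cor:bound}
If $\pi\in\Irr(G)_{H,\chi}$ then $\WO(\pi)\subset G\cdot\fp^\bot$. If $F$ is non-Archimedean then also $\overline{\WF}(\pi)\subset G\cdot\fp^\bot$.
\end{introcor}

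Gourevitch and Sayag ask whether each $\varphi\in\WO(\Sc(G)_{H,\chi})$ belongs to $\WO(\pi)$ for some $\pi\in\Irr(G)_{H,\chi}$. They treat certain $\varphi$, for spherical $H$ and under conditions on $\chi$. In complete generality the answer is negative. If $H$ is a Borel subgroup of $\mathrm{GL}_2(\mathbb Q_p)$ and $\chi=1$, then $\Irr(G)_{H,\chi}$ consists of the trivial representation, whereas $G\cdot\fp^\bot=\cN$. We show that the answer is positive for all $H$ after a generic twist, and that no twist is needed for quasi-affine $\bG/\bH$. Write $\delta_H(h):=|\det\Ad(h)|_\fh|$.

\begin{introthm}[\S\ref{sec:PfIrr}]\label{thm:irr}
Let $\bH$ and $\chi$ be arbitrary.
\begin{enumerate}[(i)]
\item There is an algebraic character $\nu$ of $\bH$ such that for all but countably many $s\in\C$ there exists $\pi_s\in\Irr(G)_{H,\chi|\nu|^s}$ with $\WO(\pi_s)=G\cdot\fp^\bot$.
\item If $\bG/\bH$ is quasi-affine, and in particular if $H$ is unimodular, one can take $\nu=1$.
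\item If $\chi\delta_H^{-1/2}$ is unitary and $s\in i\R$, one can take $\pi_s$ unitarizable.
\end{enumerate}
\end{introthm}

Thus the bound in Corollary \ref{cor:bound} is attained whenever $\bG/\bH$ is quasi-affine. Call $\pi$ generic if $\WO(\pi)$ contains a regular nilpotent element.

\begin{introcor}[\S\ref{sec:PfIrr}]\label{cor:crit}
Suppose that $\bG/\bH$ is quasi-affine. Then, for every $\chi$:
\begin{enumerate}[(i)]
\item $\Irr(G)_{H,\chi}$ contains a generic representation if and only if $\bP$ is a Borel subgroup;
\item $\Irr(G)_{H,\chi}$ contains an infinite-dimensional representation if and only if $\bP\neq\bG$.
\end{enumerate}
\end{introcor}

This extends the criteria for symmetric pairs in \cite{Pra} and \cite[Corollary G]{GS}; see also \cite[Corollary F]{GS}. We do not address the conjecture of \cite{GS2} that, for spherical $H$ and $p$-adic $F$, top orbits in the wave-front set of a distinguished representation meet $\fh^\bot$ over $\overline F$.

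\section{Preliminaries}

We fix a faithful representation of $\bG$ over $F$ and let $B$ be its trace form. It is non-degenerate on $\fg$. A functional $\varphi$ is nilpotent if $\varphi=B(f,\cdot)$ with $f\in\fg$ nilpotent. For a parabolic subalgebra $\fq$, the form $B$ identifies $\fq^\bot$ with the Lie algebra of the unipotent radical. Parabolic induction $\Ind$ is smooth and normalized.

\subsection{Smooth representations and Whittaker quotients}\label{subsec:Whit}
For Archimedean $F$, smooth representations are Fr\'echet of moderate growth, coinvariants are separated coinvariants, and Schwartz functions are as in \cite{AG}. For non-Archimedean $F$ we have $\Sc(X)=C_c^\infty(X)$. We write $\pi_{H,\chi}:=(\pi\otimes\chi)_H$.

\begin{defn}[see \cite{MW,GGS}]
A Whittaker pair is a pair $(S,\varphi)\in\fg\times\cN$ such that $\ad S$ is diagonalizable with rational eigenvalues and $\ad^*(S)\varphi=-2\varphi$. Denote the eigenspaces by $\fg^S_r$. Choose a maximal isotropic subspace $\fn\subset\fg^S_{\geq1}$ for the form $\varphi([\cdot,\cdot])$. It contains $\fg^S_{>1}$ and hence is a subalgebra. Let $N:=\exp\fn$ and $\eta_\varphi:=\xi_a\circ\varphi\circ\log$, and define $\pi_{S,\varphi}:=\pi_{N,\eta_\varphi}$.

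If $\varphi=B(f,\cdot)$ and $(e,S,f)$ is an $\mathfrak{sl}_2$-triple, this quotient is denoted by $\pi_\varphi$.
\end{defn}

For each Whittaker pair we fix an $F$-cocharacter $\gamma$ of $\bG$ and an integer $m>0$ such that $\gamma(t)$ acts on $\fg^S_r$ by $t^{mr}$. The following contraction is the one used in \cite[\S3]{GS}.

\begin{lemma}\label{lem:contract}
If $\psi\in\fg^*$ agrees with $\varphi$ on $\fn$, then $\varphi=\lim_{t\to0}t^{2m}\gamma(t)\cdot\psi$.
\end{lemma}
\begin{proof}
Since $\psi-\varphi$ vanishes on $\fg^S_{\geq2}$, it is a sum of eigenvectors $\psi_r$ of $\ad^*S$ with eigenvalues $r>-2$. Thus $t^{2m}\gamma(t)\cdot\psi=\varphi+\sum_r t^{m(r+2)}\psi_r$.
\end{proof}

\subsection{Invariant distributions}
The next theorem is known, apart from the removal of the quasi-projectivity assumption in part (i).

\begin{thm}\label{thm:dist}
Let $(S,\varphi)$ be a Whittaker pair, and let $\fn$ be as above.
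\begin{enumerate}[(i)]
\item $\Sc(X)_{S,\varphi}\neq0$ if and only if $\varphi$ vanishes on $\fn\cap\fg_x$ for some $x\in X$.
\item $(\Sc(G)_{H,\chi})_{S,\varphi}\neq0$ if and only if for some $g\in G$ the functionals $g^{-1}\cdot\varphi$ and $-d\zeta$ agree on $\fh\cap\Ad(g^{-1})\fn$.
\item Let $Q\subset G$ be a parabolic subgroup, and let $\tau\neq0$ be a finite-dimensional smooth representation of $Q$ that is trivial on unipotent elements. If $\varphi\in\fq^\bot$ then $(\Ind_Q^G\tau)_{S,\varphi}\neq0$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider the actions of $N$ on $X$, of $N\times H$ on $G$, and of $N\times Q$ on $G$. All the stabilizers are unipotent, so modular characters are trivial on them. The conditions in (i) and (ii) say that the relevant character is trivial on some stabilizer. Their necessity is \cite[Theorem 2.4(i)]{GS}, which rests on \cite{BZ,AG2}.

Conversely, each of the three conditions provides an orbit with a non-zero equivariant measure, which is tempered and, in (iii), vector-valued. For non-Archimedean $F$ this suffices. Indeed, the sections over one $N$-orbit form a subquotient of the representation, and twisted $N$-coinvariants are exact \cite[Proposition 2.35]{BZ}.

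For Archimedean $F$ we use \cite[Theorems A and B]{GSS}, restricting scalars if $F=\C$. They say that a tempered equivariant measure on one orbit implies the existence of a non-zero equivariant tempered distribution on the whole space, in two situations. The first is a connected solvable group acting on a smooth quasi-projective variety. The second is the two-sided action on $G$ of a connected subgroup of a minimal parabolic and an arbitrary algebraic subgroup, with finite-dimensional coefficients of moderate growth. The second gives (ii) and (iii).

For (i) we pass to a quasi-affine torus bundle, a standard device (see e.g.\ \cite{Hau}). Cover $\bX$ by affine open sets $\bX_1,\dots,\bX_r$. The complement of $\bX_i$ is the support of an effective divisor $D_i$. After replacing $D_i$ by a multiple, $\mathcal O(D_i)$ is $\bG$-linearizable \cite[Theorem 5.2.1]{Bri}. Let $\bY\to\bX$ be the fibre product of the associated $\mathbb G_m$-torsors. It is a $\bG$-equivariant torsor under $\mathbf T:=\mathbb G_m^r$. The canonical section of $\mathcal O(D_i)$ is a regular function on $\bY$, and its non-vanishing locus is the preimage of $\bX_i$, which is affine. Hence $\bY$ is quasi-affine.

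Let $y\in Y$ lie over $x$. The unipotent group $N_x$ acts trivially on the fibre, so the stabilizer of $y$ in $N\times T$ is $N_x\times\{1\}$. By the first situation above, $Y$ has a non-zero tempered distribution that is $(N,\eta_\varphi)$-equivariant and $T$-invariant. The torsor is Zariski locally trivial, so integration along the fibres identifies $\Sc(Y)_T$ with $\Sc(X)$. Thus the distribution descends to $X$.
\end{proof}

\section{Preliminaries on the geometry of $X$}\label{sec:Geo}

Since $\bX$ is smooth and irreducible and $F$ is local, $X$ is Zariski dense in $\bX$. Let $\bP_0$ be a minimal parabolic $F$-subgroup, with Levi subgroup $\bL_0$. The adapted parabolic $\bP\supset\bP_0$ consists of the $g\in\bG$ with $g\bP_0x=\bP_0x$ for generic $x\in\bX$. Write $\bP=\bL\bU$ with $\bL\supset\bL_0$, and let $\bP^-=\bL\bU^-$ and $\bP_0^-$ be the opposite parabolics. Let $\bL_{el}$ be the product of the isotropic $F$-simple factors of $\bL$. It contains all the unipotent elements of $L$, and $L=L_0L_{el}$.

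\begin{thm}[Local structure theorem, {\cite[Corollary 4.6]{KK}}]\label{thm:LS}
There is a smooth affine $\bL$-subvariety $\bX_{el}\subset\bX$, on which $\bL_{el}$ acts trivially and all the $\bL$-orbits are closed, such that the action map $\bU\times\bX_{el}\to\bX$ is an open embedding.
\end{thm}

Put $\bX_0:=\bU\cdot\bX_{el}$. This is an affine $\bP$-stable open set. Its $\bP$-orbits are closed, and they are separated by the $\bP$-invariant regular functions. For $x\in\bX_{el}$ we have $\bP_x=\bL_x$. By Matsushima's criterion, $\bP_x$ is therefore reductive for all $x\in\bX_0$.

Call a character $\lambda$ of $\bP$ \emph{strictly dominant} if $\langle\lambda,\beta^\vee\rangle>0$ for all the absolute roots $\beta$ of $\bU$. The next two lemmas are adapted from Knop's approach to the local structure theorem \cite{Kno2,KK}.

\begin{lemma}\label{lem:q}
Let $x\in X_0$ and $\mathbf\Omega:=\{g\in\bG\mid gx\in\bX_0\}$.
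\begin{enumerate}[(i)]
\item There are $q\in F[\bG]$ and $F$-characters $\lambda$ of $\bP$ and $\nu$ of $\bG_x$ such that $q(1)=1$, the non-vanishing locus of $q$ is $\mathbf\Omega$, and
$$q(pgh)=\lambda(p)^{-1}q(g)\nu(h)^{-1}\qquad(p\in\bP,\ h\in\bG_x).$$
\item For any such $q$, the character $\lambda$ is strictly dominant.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The open set $\mathbf\Omega$ is affine, so its complement is a divisor (possibly empty). Since $\bG$ has finite Picard group, this complement is the zero set of some $q_0\in\overline F[\bG]$. The connected group $\bP\times\bG_x^0$ preserves the zero set, so $q_0$ is semi-invariant under it, by Rosenlicht's theorem on units. Take the product of the right translates of $q_0$ by representatives of $\bG_x/\bG_x^0$, then the product of the Galois conjugates of the result, and normalize.

(ii) We work over $\overline F$. The function $q$ is a highest weight vector of weight $\lambda$ for the left regular representation. Let $\bP'\supset\bP$ be the parabolic that stabilizes its line. Then $\lambda$ extends to $\bP'$, we have $\bP'\subset\mathbf\Omega$, and our claim is that $\bP'=\bP$.

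Let $a$ be a $\bP$-invariant regular function on $\bX_0$. For large $k$, the function $b(g):=a(gx)q(g)^k$ is regular on $\bG$. The function $p'\mapsto\lambda(p')^kb(p')=a(p'x)$ is regular on the complete connected variety $\bP\backslash\bP'$, and hence constant. As such functions $a$ separate orbits, we get $\bP'x=\bP x$. Therefore $\bP'/\bP\cong\bP'_x/\bP_x$. The right-hand side is affine because $\bP_x$ is reductive. So $\bP'/\bP$ is a point.
\end{proof}

\begin{lemma}\label{lem:Lambda}
Let $\lambda$ be a strictly dominant $F$-character of $\bP$.
\begin{enumerate}[(i)]
\item $\Lambda:=\{\psi\in\fg^*\mid\psi|_\fp=d\lambda\}$ is a single $U$-orbit.
\item $G\cdot(\fp^-)^\bot\subset G\cdot\fp^\bot$.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $B$ identifies $\Lambda$ with $z+\fu$, where $z$ is central in $\fl$. Strict dominance implies that $\ad z$ is invertible on $\fu$ and on $\fu^-$. Hence $\Ad(U)(tz)=tz+\fu$ and $\Ad(U^-)(tz)=tz+\fu^-$ for all $t\in F^\times$. This gives (i).

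For (ii), write $G=KP$ with $K$ compact, and let $f\in\fu^-$. Then
$$tz+f\in\Ad(G)(tz)=\Ad(K)(tz+\fu).$$
Letting $t\to0$ gives $f\in\Ad(K)\fu$.
\end{proof}

\section{Proof of Theorem \ref{thm:geo}}\label{sec:PfGeo}

We first express the adapted parabolic through a closed condition on stabilizers. For a simple restricted root $\alpha$, let $\fu^\alpha$ be the sum of the restricted root spaces $\fg_\beta$ over the positive roots $\beta$ in which $\alpha$ occurs. It is an ideal of $\fp_0$. Call a subalgebra $\fk\subset\fg$ \emph{large} if
$$\fk\cap\Ad(g)\fu^\alpha\neq0\quad\text{for all $g\in G$ and all simple restricted roots $\alpha$ of $\bL$.}$$
This is a $G$-invariant Zariski closed condition on each Grassmannian of $\fg$.

\begin{lemma}\label{lem:large}
\begin{enumerate}[(i)]
\item For every $x\in X$, the subalgebra $\fg_x$ is large.
\item Every large parabolic subalgebra contains a $G$-conjugate of $\fp^-$.
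\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\alpha$ be a simple restricted root of $\bL$. Then $\fg_\alpha\subset\fl_{el}\cap\fu^\alpha$. For $x=ux'$ with $u\in\bU$ and $x'\in\bX_{el}$, we get $\Ad(u)\fg_\alpha\subset\fg_x\cap\fu^\alpha$. So the map $\fu^\alpha\to T_x\bX$ fails to be injective for $x$ in a dense open set, and hence for all $x$. Now apply this to $g^{-1}x$.

(ii) After conjugation by $G$, the parabolic subalgebra contains $\fp_0^-$ and corresponds to a set $J$ of simple restricted roots. It meets $\fu^\alpha$ non-trivially only if $\alpha\in J$. So $J$ contains all the simple restricted roots of $\bL$.
\end{proof}

We will use the following theorem.

\begin{thm}[{\cite[Proposition 3.1]{BT}}]\label{thm:BT}
For every unipotent $F$-subgroup $\mathbf V\subset\bG$ there is a parabolic $F$-subgroup that contains the normalizer of $\mathbf V$, and whose unipotent radical contains $\mathbf V$.
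\end{thm}

\begin{lemma}\label{lem:parab}
Let $f\in\fg$ be nilpotent and $\varphi=B(f,\cdot)$. Let $\fk\subset\fg$ be a subalgebra with $[f,\fk]\subset\fk$ and $\varphi([\fk,\fk])=0$. Then there is a parabolic subalgebra $\fq\subset\fg$ with $\fk\subset\fq$ and $\varphi\in\fq^\bot$.
\end{lemma}
\begin{proof}
The space $\fe:=\fk+Ff$ is a subalgebra, which we view as an algebra of matrices. Since $B(f,[f,y])=0$ for all $y$, the element $f$ belongs to the ideal
$$\fr:=\{y\in\fe\mid B(y,[\fe,\fe])=0\}.$$
By Cartan's criterion $\fr$ is solvable. By Lie's theorem, the set $\fm$ of nilpotent elements of $\fr$ is a subspace. For $y\in\fe$ the algebra $\fr+Fy$ is solvable as well, so $[y,\fr]\subset\fm$. Thus $\fm$ is an ideal of $\fe$ that consists of nilpotent elements and contains $f$.

Apply Theorem \ref{thm:BT} to $\exp\fm$. The resulting $\fq$ contains the normalizer of $\fm$, and hence $\fk$. The element $f$ lies in the Lie algebra of the unipotent radical, that is, $\varphi\in\fq^\bot$.
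\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Let $\varphi=B(f,\cdot)$ be nilpotent, and suppose that $\varphi=\lim\psi_i$ with $\psi_i\in[\fg_{x_i},\fg_{x_i}]^\bot$. Passing to a subsequence, we may assume that the $\fg_{x_i}$ have a common dimension $d$ and converge to some $\fk_0$ in the compact Grassmannian of $d$-dimensional subspaces of $\fg$.

Let $\mathbf Z$ be the projective $F$-variety of large $d$-dimensional subalgebras $\fk$ with $\varphi([\fk,\fk])=0$. By Lemma \ref{lem:large}(i) and continuity, $\fk_0\in Z$. The group $\exp(Ff)$ fixes $\varphi$, so it acts on $Z$. The orbit map $t\mapsto\Ad(\exp tf)\fk_0$ extends to an $F$-morphism $\mathbb P^1\to\mathbf Z$. Its value $\fk$ at $\infty$ is an $F$-point fixed by $\exp(Ff)$, so $[f,\fk]\subset\fk$.

Lemma \ref{lem:parab} gives a parabolic subalgebra $\fq\supset\fk$ with $\varphi\in\fq^\bot$. Since $\fk$ is large, so is $\fq$. By Lemma \ref{lem:large}(ii), $\varphi\in G\cdot(\fp^-)^\bot$. A strictly dominant $F$-character of $\bP$ exists (for example $\det\Ad|_\fu$), so Lemma \ref{lem:Lambda}(ii) gives $\varphi\in G\cdot\fp^\bot$.
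\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:twisted}}\label{sec:PfMain}

An element of $\fp^\bot$ need not lie in the image of the moment map. However, by Theorem \ref{thm:dist} only its restriction to $\fn$ matters. So we are free to add to it a functional of weight zero, and this is what the following proposition does.

\begin{prop}\label{prop:lower}
Let $x\in X_0$, let $\zeta:\bG_x\to\mathbb G_a$ be an $F$-homomorphism, and let $(S,\varphi)$ be a Whittaker pair with $\varphi\in G\cdot\fp^\bot$. Then there exists $g\in G$ such that $g^{-1}\cdot\varphi$ and $d\zeta$ agree on $\fg_x\cap\Ad(g^{-1})\fg^S_{>0}$.
\end{prop}
\begin{proof}
Take $q,\lambda,\nu$ from Lemma \ref{lem:q}, and $\Lambda$ from Lemma \ref{lem:Lambda}. Let $\psi_1\in\fg^*$ be the differential of $-q$ at $1$. It restricts to $d\lambda$ on $\fp$ and to $d\nu$ on $\fg_x$. Since $\bP_x$ is reductive, $d\zeta$ vanishes on $\fp\cap\fg_x$. So there is $\psi_2\in\fp^\bot$ that restricts to $d\zeta$ on $\fg_x$. Put $\psi:=\psi_1+\psi_2$. Then $\psi\in\Lambda$. As $d\nu$ vanishes on nilpotent elements,
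\begin{equation}\label{=psi}
\psi(y)=d\zeta(y)\quad\text{for all nilpotent }y\in\fg_x.
\end{equation}

Next, the closed subvariety $\{g\bP\mid g^{-1}\cdot\varphi\in\fp^\bot\}$ of $\bG/\bP$ has an $F$-point. It is stable under the cocharacter $\gamma$, since $\gamma$ preserves the line of $\varphi$. Taking the limit under $\gamma(t)$ as $t\to0$, we obtain a $\gamma$-fixed $F$-point on it. Recall that $(\bG/\bP)(F)=G/P$. Conjugating $(S,\varphi)$ by $G$, we may thus assume that $\varphi\in\fp^\bot$ and that $\gamma$ takes values in $\bP$.

Now the restriction $\fg^*\to\fp^*$ commutes with $\gamma$, and $\gamma$ fixes $d\lambda$. Hence the weight zero component $\psi_0$ of $\psi$ lies in $\Lambda$, and so does $\psi_0+\varphi$. By Lemma \ref{lem:Lambda}(i), $\psi_0+\varphi=u\cdot\psi$ for some $u\in U$. Since $\psi_0$ vanishes on $\fg^S_{>0}$, the functionals $u^{-1}\cdot\varphi$ and $\psi$ agree on $\Ad(u^{-1})\fg^S_{>0}$. This space consists of nilpotent elements, so \eqref{=psi} shows that $g=u$ has the required property.
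\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(S,\varphi)$ be a Whittaker pair. It is enough to prove that
$$\Sc(X)_{S,\varphi}\neq0\ \Longrightarrow\ \varphi\in\cM\ \Longrightarrow\ \varphi\in G\cdot\fp^\bot\ \Longrightarrow\ \Sc(X)_{S,\varphi}\neq0 .$$
Note that $\Im\mu=\bigcup_{x\in X}\fg_x^\bot$ is a $G$-invariant cone.

If $\Sc(X)_{S,\varphi}\neq0$, then by Theorem \ref{thm:dist}(i) there are $x\in X$ and $\psi\in\fg_x^\bot$ with $\psi|_\fn=\varphi|_\fn$. Lemma \ref{lem:contract} gives $\varphi\in\cM$. The second implication follows from Theorem \ref{thm:geo}. For the third, apply Proposition \ref{prop:lower} to any $x\in X_0$ and $\zeta=0$. It shows that $\varphi$ vanishes on $\fn\cap\fg_{gx}$, and Theorem \ref{thm:dist}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $\bX:=\bG/\bH$. Since $G$ is Zariski dense in $\bG$, the $G$-orbit of the base point meets $X_0$. Conjugating $(\bH,\chi)$ by $G$, we may assume that the base point lies in $X_0$.

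Suppose that $(\Sc(G)_{H,\chi})_{S,\varphi}\neq0$, and take $g$ as in Theorem \ref{thm:dist}(ii). There is $\psi\in\fg^*$ that agrees with $\varphi$ on $\fn$ and satisfies $p_\fh(g^{-1}\cdot\psi)=-d\zeta$. Lemma \ref{lem:contract} gives $\varphi\in\overline{G\cdot Fp_\fh^{-1}(d\zeta)}$.

We have $Fp_\fh^{-1}(d\zeta)\subset[\fh,\fh]^\bot$. So by Theorem \ref{thm:geo}, any nilpotent element of $\overline{G\cdot Fp_\fh^{-1}(d\zeta)}$ lies in $G\cdot\fp^\bot$.

Finally, if $\varphi\in G\cdot\fp^\bot$, then Proposition \ref{prop:lower} for $-\zeta$ and Theorem \ref{thm:dist}(ii) give $(\Sc(G)_{H,\chi})_{S,\varphi}\neq0$. This closes the circle of implications. The equality $\overline{G\cdot\fh^\bot}\cap\cN=G\cdot\fp^\bot$ is the case $\zeta=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:irr} and Corollary \ref{cor:crit}}\label{sec:PfIrr}

In this section $\bX=\bG/\bH$. Let $\bA$ be the maximal split central torus of $\bL$, so that $L/L_{el}A$ is compact. Call a representation $\sigma$ of $L$ \emph{elementary} if it is irreducible, finite-dimensional, trivial on $L_{el}$, and a twist of a unitary representation by a positive character. The representations $\pi_s$ will be
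$$I(s):=\Ind_P^G(\sigma\otimes|\lambda|^s)$$
for a suitable elementary $\sigma$.

\subsection{Irreducibility}
The generic irreducibility theorem says that parabolic induction of an irreducible representation is irreducible after a twist by an unramified character in general position. The exceptions lie in a proper Zariski closed set for non-Archimedean $F$ \cite{Sau,Dat}, and in countably many hyperplanes for Archimedean $F$ \cite[Theorem 1.1]{Ren}. We need the following variant along a line (cf.\ \cite{Dat}).

\begin{lemma}\label{lem:irr}
If $\sigma$ is elementary and $\lambda$ is strictly dominant, then $I(s)$ is irreducible for all but countably many $s$.
\end{lemma}
\begin{proof}
Join $P$ to $P^-$ by a chain of adjacent parabolics with Levi subgroup $L$. Two neighbours in the chain generate a parabolic with a Levi subgroup $M$ in which $L$ is a maximal proper Levi subgroup. No non-zero multiple of $\lambda$ extends to $\mathbf M$. So by generic irreducibility for $M$, the two inductions of $\sigma|\lambda|^s$ to $M$ are irreducible for $s$ outside a countable set. They have the same character, and are therefore isomorphic. By induction in stages, $I(s)\cong\Ind_{P^-}^G(\sigma|\lambda|^s)$ outside a countable set.

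The representation $\sigma_0:=\sigma|_{L_0}\otimes\delta_{P_0\cap L}^{1/2}$ is irreducible. Moreover, $\sigma$ is a quotient of $\Ind_{P_0\cap L}^L\sigma_0$ and a subrepresentation of $\Ind_{P_0^-\cap L}^L\sigma_0$. For $\Re s\gg0$, the representation $\Ind_{P_0}^G(\sigma_0|\lambda|^s)$ is a standard module. Its Langlands quotient $J$ is its only irreducible quotient and occurs in it once. It is also the only irreducible subrepresentation of $\Ind_{P_0^-}^G(\sigma_0|\lambda|^s)$, see \cite{BW}. So for some $s$, the representation $I(s)$ has $J$ as a quotient and as its only irreducible subrepresentation, with multiplicity one. This $I(s)$ is irreducible.

Realize all the $I(s)$ on one space by restriction to a maximal compact subgroup $K$ with $G=PK$. Exhaust the $K$-finite vectors by a sequence of finite sums of $K$-isotypic components. On each of these, the corresponding Hecke algebra acts by matrices that are holomorphic in $s$. By Burnside's theorem they span the full matrix algebra for one $s$, and hence for all $s$ outside a discrete set. The lemma follows.
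\end{proof}

\begin{remark}
The value $s=0$ may be exceptional even for trivial $\sigma$. For $\mathrm{Sp}_{2n}(\R)$ acting on $\R^{2n}\setminus\{0\}$ with $n\geq2$, the symplectic Fourier transform is a non-scalar endomorphism of $\Ind_P^G1$. For this reason we do not use \cite[Proposition E(i)]{GS}.
\end{remark}

\subsection{Choice of the data}
We first check that $\bX$ is quasi-affine if $H$ is unimodular. In that case $\bH^0$ fixes a non-zero vector $w\in\bigwedge^{\dim\fh}\fh\subset\bigwedge^{\dim\fh}\fg$, and it is normal in $\bG_w$. So $\bG/\bH^0$ is a torsor under the affine group $\bG_w/\bH^0$ over the quasi-affine orbit $\bG w$. Hence $\bG/\bH^0$ is quasi-affine, and so is its finite quotient $\bX$.

Suppose that $\bX$ is quasi-affine. By \cite[Proposition 3.10]{KK} (see \cite[\S2]{GSS} for the quasi-affine version), there is a non-zero $\bP_0$-semi-invariant $a\in F[\bX]$ that vanishes outside $\bX_0$. It is $\bU$-invariant, so by Theorem \ref{thm:LS} it is $\bL_{el}$-invariant, and hence $\bP$-semi-invariant. In this case we replace $\bX_{el}$ by its open subset $\{a\neq0\}$, which still satisfies Theorem \ref{thm:LS}.

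Return to arbitrary $\bH$. Conjugating $\bH$ by $G$, we may assume that the base point $x$ lies in $X_{el}$, and is so generic that $\bA_x$ acts trivially on $\bX_{el}$. Take $q,\lambda,\nu$ as in Lemma \ref{lem:q}. In the quasi-affine case we take $q(g):=a(gx)/a(x)$, so that $\nu=1$. The group $\bC:=\bP\cap\bH=\bL_x$ is reductive and contains $\bL_{el}$. The double coset $\bO:=\bP\bH$ is closed in $\mathbf\Omega=\{q\neq0\}$.

\begin{lemma}\label{lem:sigma}
There are an elementary representation $(\sigma,V)$ and a non-zero $v\in V^*$ such that
$$v\circ\sigma(c)=\chi'(c)\,v\quad\text{for all }c\in C,\qquad\text{where }\chi':=(\chi\delta_H^{-1}\delta_P^{-1/2})|_C .$$
If $\chi\delta_H^{-1/2}$ is unitary then $\sigma$ can be chosen unitary.
\end{lemma}
\begin{proof}
We have $\fg/\fh\cong\fu\oplus T_x\bX_{el}$ as $C$-modules. The cocompact subgroup $L_{el}(A\cap C)$ of $C$ acts trivially on the second summand. Taking absolute values of determinants gives $\delta_P|_C=\delta_H^{-1}|_C$. So $\chi'=\chi\delta_H^{-1/2}|_C$. This character is trivial on $L_{el}$, by \eqref{=chi}.

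Extend $\chi'|_{A\cap C}$ to $A$, unitarily if $\chi'$ is unitary. This extends $\chi'$ to a character $\omega$ of the closed subgroup $CA\subset L$. Let $\omega_+$ be the positive character of $L$ that agrees with $|\omega|$ on $A$. Then $\omega\omega_+^{-1}$ is unitary, because $L_{el}A$ is cocompact in $CA$.

Induce $\omega\omega_+^{-1}$ from $CA$ to $L$. On the result $L_{el}$ acts trivially and $A$ acts by a character. By the Peter--Weyl theorem, it contains an irreducible finite-dimensional space of continuous functions. Let $\sigma$ be the twist of this space by $\omega_+$, and let $v$ be evaluation at $1$.
\end{proof}

\subsection{Construction of the functionals}
\begin{prop}\label{prop:functional}
For all but countably many $s$, the representation $I(s)$ has a non-zero $(H,\chi|\nu|^s)$-equivariant functional.
\end{prop}
\begin{proof}
Let $d_rp$ be a right Haar measure on $P$. Let $d\dot h$ be the quotient of a left Haar measure on $H$ by a Haar measure on $C$. By Lemma \ref{lem:sigma}, the formula
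$$\xi(\phi):=\int_{C\backslash H}\int_P v\bigl(\sigma(p)^{-1}\phi(ph)\bigr)\,\delta_P(p)^{-1/2}\chi(h)^{-1}\delta_H(h)\,d_rp\,d\dot h$$
defines a non-zero $V^*$-valued measure on the closed subset $PH$ of $\Omega$. The measure $|q|^s\xi$ is given by the same formula with $\sigma|\lambda|^s$ and $\chi|\nu|^s$ in place of $\sigma$ and $\chi$. By Frobenius reciprocity, it suffices to find a non-zero (tempered) distribution on $G$ with the same $P\times H$-equivariance as $|q|^s\xi$.

For Archimedean $F$ this is the method of \cite[\S\S3--4]{GSS}. The measure $\xi$ is tempered and holonomic on $\Omega$, being an equivariant measure on one orbit. For $\Re s\gg0$ the product $|q|^s\xi$ extends to an equivariant tempered distribution on $G$. By Bernstein's theorem this family continues meromorphically to $\C$. Its leading Laurent coefficient at any given $s$ is the required distribution.

Let $F$ be non-Archimedean. We claim that $|q|^s\xi$ is a locally finite measure on $G$ for $\Re s\gg0$. Since $\bC$ is reductive, some power of the canonical bundle of $\bO$, say the $k$-th, has a nowhere vanishing $\bP\times\bH$-semi-invariant section $\varpi$. The ratio of the total variation of $\xi$ to $|\varpi|^{1/k}$ is a constant times a positive character of $P\times H$ that is trivial on the stabilizer. This character is a product of real powers of absolute values of algebraic characters. Since valuations are integers, we can write it as $\prod|u_i|^{a_i}$, where the algebraic characters $u_i$ are themselves trivial on the stabilizer. They are thus invertible regular functions on $\bO$.

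Let $\bY$ be a resolution of the closure of $\bO$ in $\bG$ that is an isomorphism over $\bO$. Then $\bO=\{q\neq0\}\subset\bY$. So for large $j$, all of $q^j\varpi$ and $q^ju_i^{\pm1}$ are regular on $\bY$. As $Y\to G$ is proper, the claim follows. This proves the proposition for $\Re s\gg0$.

We conclude by Bernstein's continuation principle. The twisted $H$-coinvariants of the $I(s)$ are the fibres of one countably generated module $E$ over $\C[z^{\pm1}]$, where $z=\kappa^{-s}$ and $\kappa$ is the order of the residue field. Uncountably many fibres are non-zero, so $E$ is not a torsion module. Thus there is a non-zero homomorphism $E\to\C(z)$. Outside a countable set of values of $z$, it has no pole and specializes to a non-zero functional on the fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
By Lemma \ref{lem:irr} and Proposition \ref{prop:functional}, $\pi_s:=I(s)$ belongs to $\Irr(G)_{H,\chi|\nu|^s}$ for all but countably many $s$. Theorem \ref{thm:dist}(iii) gives $G\cdot\fp^\bot\subset\WO(\pi_s)$, and Corollary \ref{cor:bound} gives the opposite inclusion. This proves (i). Part (ii) holds by our choice of $q$. Under the assumptions of (iii), $\sigma|\lambda|^s$ is unitary by Lemma \ref{lem:sigma}, and so $I(s)$ is unitarizable.
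\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
The set $G\cdot\fp^\bot$ contains a regular nilpotent element if and only if $\bP$ is a Borel subgroup. So (i) follows from Corollary \ref{cor:bound} and Theorem \ref{thm:irr}.

If $\bP\neq\bG$, then the representations $I(s)$ above are infinite-dimensional. If $\bP=\bG$, then $L_{el}$ is a normal subgroup of $G$ that lies in $H$, and $\chi$ is trivial on it. Let $\pi\in\Irr(G)_{H,\chi}$. The $G$-translates of its equivariant functional separate vectors, and all of them are $L_{el}$-invariant. So $\pi$ factors through $G/L_{el}$, which is compact modulo its center. Hence $\pi$ is finite-dimensional.
\end{proof}

\end{document}
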